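# Heegaard Floer homology is functorial under cobordisms over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heegaard Floer cobordism maps are well defined over $\mathbb Z$, with no sign ambiguity, once the cobordism is given a homology orientation. They satisfy the composition law exactly. This extends the integral naturality theorems of Gartner and of Abouzaid–Manolescu from diffeomorphisms to cobordisms.

## 1. Introduction

All 3-manifolds are closed, connected, oriented and based. A *cobordism* $W:Y_0\to Y_1$ is smooth, compact, connected and oriented, and carries a properly embedded arc joining the basepoints. Diffeomorphisms preserve all this data. We write $HF^\circ$ for any of $\widehat{HF},HF^-,HF^+,HF^\infty$.

**Previous results.** Ozsváth and Szabó defined $HF^\circ$ up to isomorphism [OS04] and constructed cobordism maps [OS06]. Their proof that these maps are well defined had a gap concerning naturality.

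- Over $\mathbb F_2$, Juhász, Thurston and Zemke proved naturality under diffeomorphisms [JTZ]. Functoriality under cobordisms was proved by Zemke [Z], and for $\widehat{HF}$ by Juhász [J16].
- Over $\mathbb Z$, Gartner proved naturality under diffeomorphisms up to sign [Ga, Theorem 1.1]. He predicted functoriality under cobordisms up to sign.
- The best previous result is due to Abouzaid and Manolescu [AM, Theorem 1.1]: naturality under diffeomorphisms over $\mathbb Z$, with no sign ambiguity. They announce, as future work, cobordism maps determined by homology orientations.

To my knowledge no proof of integral functoriality has appeared, even up to sign. We prove the exact statement.

Let $\Lambda(W)$ be the infinite cyclic group whose two generators are the *homology orientations* of $W$. As in [KM], these are the orientations of $H^1(W;\mathbb R)\oplus H^+(W;\mathbb R)\oplus H^1(Y_1;\mathbb R)$. Their composition is defined in §2.

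**Theorem A.** *There are $\mathbb Z[U]$-modules $HF^\circ(Y,\mathfrak s)$, functorial under diffeomorphisms and isomorphic to those of [AM], and $\mathbb Z[U]$-linear maps*
$$F_{W,\mathfrak s}:\Lambda(W)\otimes HF^\circ(Y_0,\mathfrak s|_{Y_0})\longrightarrow HF^\circ(Y_1,\mathfrak s|_{Y_1}),\qquad \mathfrak s\in\mathrm{Spin}^c(W),$$
*given by signed versions of the counts in [OS06], with the following properties.*

1. *If a diffeomorphism $\Phi:W\to W'$ restricts to $\phi_i$ on $Y_i$, then*
$$\phi_{1*}F_{W,\mathfrak s}(o\otimes x)=F_{W',\Phi_*\mathfrak s}(\Phi_*o\otimes\phi_{0*}x).$$
2. *The mapping cylinder of a diffeomorphism $\phi$ has $\Lambda=\mathbb Z$ and induces $\phi_*$.*
3. *If $W=W_2\circ W_1$, then*
$$F_{W_2,\mathfrak s_2}\big(o_2\otimes F_{W_1,\mathfrak s_1}(o_1\otimes x)\big)=\sum_{\mathfrak s|_{W_i}=\mathfrak s_i}F_{W,\mathfrak s}\big((o_2\circ o_1)\otimes x\big).$$

The factor $\Lambda(W)$ cannot be removed.

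**Proposition B.** *No choice of overall signs for the cobordism and diffeomorphism maps makes property 1 hold without homology orientations.*

The proof has two main new ingredients. In §4, a period map identifies the orientation line of a linear Cauchy–Riemann problem on $H_1(\Sigma)$ with $\Lambda(W)$, compatibly with gluing. In §5, neck stretching is realised as a smooth deformation of complex manifolds, which determines the signs in connected sums.

We use the analytic foundations of [OS04], the Cerf theory of [JTZ, J16], and the part of [AM] stated as Theorem 6.1. Diagrams are always put in strongly admissible position, and a repeated curve is replaced by a small translate. We do not treat disconnected ends or the mixed invariants of closed 4-manifolds.

## 2. Homology orientations

A *line* is an infinite cyclic group with a parity. Tensor factors are always reordered by the Koszul rule. For a real vector space $E$, let $|E|$ be the line generated by its orientations, with parity $\dim E$. Homology of manifolds has real coefficients unless stated otherwise.

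Let $N\subset H_2(W,Y_0)$ be the image of $H_2(W)$. The intersection form descends to $N$, and its radical $R$ is the image of $H_2(Y_1)$. Poincaré duality gives an exact sequence
$$0\to H_3(W,Y_0)\to H^1(W)\to H^1(Y_1)\to R\to0 .$$

Let $P\subset N$ be a nonnegative subspace of the largest possible dimension, $b^+(W)+\dim R$. Modulo $R$, such subspaces are the graphs of maps of norm at most one from a fixed positive part to its orthogonal complement. They form a convex set, so $|P|$ is independent of $P$. Put
$$\Lambda(W)=|P|\otimes|H_3(W,Y_0)|^{-1}.$$
By the exact sequence, this is the line described in §1. The number
$$\dim P-\dim H_3(W,Y_0)=\tfrac12\big(\chi(W)+\sigma(W)+b_1(Y_1)-b_1(Y_0)\big)\tag{2.1}$$
is additive under composition.

Let $W=W_2\circ W_1$, with $W_i:Y_{i-1}\to Y_i$ and chosen subspaces $P_i$. Let $P\subset N(W)$ be spanned by the images of $P_1$ and of the preimage of $P_2$ in $H_2(W_2)$. These two images are orthogonal, so $P$ is nonnegative. Since $P_1$ contains the image of $H_2(Y_1)$, the sequence of the triple $(W,W_1,Y_0)$ restricts to an exact sequence
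$$0\to H_3(W_1,Y_0)\to H_3(W,Y_0)\to H_3(W_2,Y_1)\to P_1\to P\to P_2\to0.\tag{2.2}$$
By (2.1), $P$ has the largest possible dimension.

Let $C^+(W)$ be the complex of cellular chains of $(W,Y_0)$ of degree at least 3, together with the 2-cycles whose class lies in $P$. Then (2.2) is the homology sequence of
$$0\to C^+(W_1)\to C^+(W)\to C^+(W_2)\to0.$$
Taking determinants [KnM] defines an associative composition $\Lambda(W_2)\otimes\Lambda(W_1)\cong\Lambda(W)$. This is our convention; compare [KM, Sc]. Two cases will be used.

- **(2a)** If there are only 2-handles, composition is given by $0\to P_1\to P\to P_2\to0$.
- **(2b)** Suppose a 1- or 3-handle and some further handles of a single index are attached to $Y_0$ along disjoint regions, with all levels connected. Then $C^+(W)$ is a direct sum, and both orders of attachment give the direct sum isomorphism.

## 3. Orientation lines

### Framed problems

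Let $\Delta_n$ be a disc with edges $e_0,\dots,e_n$, with $n$ input ends and one output end. A *problem* is a complex vector bundle on $\Delta_n$ with totally real boundary conditions, which on each end are a constant pair of transverse Lagrangians. It is *framed* by real vector spaces $L_0,\dots,L_n$ if the boundary condition on $e_k$ is identified with the constant bundle $L_k$.

We call the data on an end a *corner*. Up to a contractible choice, a framed corner is just the nondegenerate pairing $L_j\times L_k\to\mathbb R$ given by the symplectic form. A problem has a Cauchy–Riemann operator $\mathsf D$ and a line $|\mathsf D|=|\ker\mathsf D|\otimes|\operatorname{coker}\mathsf D|^{-1}$.

**Lemma 3.1.** *Two framed problems with the same corners have canonically isomorphic lines. The isomorphisms respect deformation, gluing and direct sum.*

*Proof.* This is the usual construction of orientations from trivialised boundary conditions [FOOO, Se]. The framings and corners identify the two bundles over the boundary and the ends. If the relative Chern number is zero, the identification extends over $\Delta_n$. The extension is unique up to homotopy, since $\pi_2GL_g(\mathbb C)=0$.

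In general, first glue to one problem, at an interior point, a complex linear operator on a bundle of suitable degree over $S^2$. This changes the index by a complex virtual vector space. Complex orientations are canonical and even, and they respect sums and gluing. ∎

Let $\Sigma$ be a Heegaard surface of genus $g$ with basepoint $z$. Let $V=H_1(\Sigma)$, with intersection form $\omega$ and a compatible complex structure. Curve systems $\alpha,\beta,\gamma,\delta$ span Lagrangians $A,B,C,D\subset V$. Sending a unit tangent vector of $\alpha_i$ to the class of $\alpha_i$, oriented by that vector, frames the torus $\mathbb T_\alpha$ by $A$. So every Whitney polygon $u$ gives a framed problem, with operator $\mathsf D_u$.

Given Lagrangians $L_0,\dots,L_n\subset V$, the *linear model* is the constant bundle $V$ with boundary conditions $e^{i\varepsilon_k}L_k$. Here the $\varepsilon_k$ are small and strictly monotone in $k$, so the rotated spaces are pairwise transverse. For $(L,L,L)$, one sense of monotonicity gives index $0$ and the other gives index $-g$. We always use the first.

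The remaining choices are contractible. Write $\lambda(L_0,\dots,L_n)$ for the line of the linear model. For $n=1$ it is $\mathbb Z$.

### The complexes

For $x\in\mathbb T_\alpha\cap\mathbb T_\beta$, let $o_x$ be the line of any framed strip whose input is the linear corner of $(A,B)$ and whose output is the corner at $x$. For a polygon $u$ from $x_1,\dots,x_n$ to $y$, gluing and Lemma 3.1 give
$$|\mathsf D_u|\otimes o_{x_n}\otimes\dots\otimes o_{x_1}\cong o_y\otimes\lambda(L_0,\dots,L_n).\tag{3.1}$$

Put $CF^-(\alpha,\beta)=\bigoplus_x o_x\otimes\mathbb Z[U]$, and derive the other flavours as usual. For a regular strip of index one, translation gives a generator of $|\mathsf D_u|$. For a regular triangle of index zero, $|\mathsf D_u|=\mathbb Z$. So (3.1) defines the differential and even maps
$$\mu:\lambda(A,B,C)^{-1}\otimes CF^-(\beta,\gamma)\otimes CF^\circ(\alpha,\beta)\to CF^\circ(\alpha,\gamma).$$

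These are the usual Floer operations, tensored with constant lines. Indeed, Pin structures on $A$ and $B$ give Lie group Pin structures on the tori. The usual orientation line of $x$ is then $o_x\otimes\ell$, where $\ell$ is the orientation line of the linear corner. In particular
$$CF^\circ_{AM}(\alpha,\beta)=CF^\circ(\alpha,\beta)\otimes\ell(V,A,B).\tag{3.2}$$
Here $\ell$ is computed with the canonical coupled Spin structure of [AM], and it depends only on the linear data $(V,A,B)$.

Consequently $\partial^2=0$ and $\mu$ is a chain map. Moreover $\mu$ is associative up to homotopy, with the usual $\mathrm{Spin}^c$ sums [OS04, Theorem 8.16], relative to the gluing isomorphisms
$$\lambda(A,C,D)\otimes\lambda(A,B,C)\cong\lambda(A,B,C,D)\cong\lambda(A,B,D)\otimes\lambda(B,C,D).\tag{3.3}$$

### Genus one

On a torus, let $c,c'$ be parallel curves meeting in an upper generator $\theta^+$ and a lower generator $\theta^-$. Let $d$ be dual to $c$. In rank one, a framed corner is just a sign. Call an intersection point *positive* if its sign is that of the linear corner. Its line then has a preferred generator.

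**Lemma 3.2.**

1. *The points $\theta^+$ and $c\cap d$ are positive.*
2. *A small triangle with three positive corners has an invertible linear model, and it counts $+1$.*
3. *We have $\widehat{CF}(c,c')=\mathbb Z\theta^+\oplus|H_1(c)|$ with zero differential. Multiplication by $\theta^+$ on either side is the identity.*

*Proof.* In rank one, the parity of the index is determined by the product of the corner signs. Problems with equal corners and equal index are homotopic, and operators of nonnegative index are surjective.

(1) At $c\cap d$, both signs equal $c\cdot d$. The small triangle with three corners $\theta^+$ has index zero, as does the linear model of $(L,L,L)$. Reversing all three signs would change the parity, so $\theta^+$ is positive.

(2) The linear model has index $0$ or $-1$, so by parity its index is $0$. It is therefore homotopic to the given problem through invertible operators.

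(3) The line $o_{\theta^-}$ is the line of a strip of index one. Evaluation on $e_0$ identifies its kernel with $H_1(c)$. The translation vectors of the two bigons point in opposite directions along $c$, so the bigons cancel. Multiplication by $\theta^+$ acts on $o_{\theta^-}$ by a sign $s$. Associativity and (2) give $s^2=s$. ∎

Call $(\beta,\gamma)$ *standard* if it is a connected sum of genus one diagrams of the types $(c,c')$ and $(c,d)$. At its top intersection point, the straight line from the corner pairing to the linear one consists of nondegenerate pairings. This gives the *positive generator* of the top group of $HF^-(\beta,\gamma)$. It is preserved by diffeomorphisms of diagrams.

## 4. Linear polygons and homology orientations

For Lagrangians $L_0,\dots,L_n$, put
$$T(L_0,\dots,L_n)=\Big\{(l_k)\in\bigoplus L_k:\ \sum l_k=0\Big\}.$$
Let $q(l)$ be $-2$ times the symplectic area of the closed polygon with sides $l_k$, taken in the boundary order of $\Delta_n$. This is the quadratic space of Wall and Kashiwara; see [W, Th].

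For pairwise transverse Lagrangians, $\dim T=(n-1)g$, and extension by zero gives orthogonal decompositions
$$T(L_0,L_2,L_3)\oplus T(L_0,L_1,L_2)=T(L_0,\dots,L_3)=T(L_0,L_1,L_3)\oplus T(L_1,L_2,L_3).\tag{4.1}$$

Write $T^+$ for a maximal positive definite subspace. The line $|T^+|$ is independent of this choice. Bases of two such subspaces define the same orientation exactly when their mutual pairing has positive determinant.

**Lemma 4.1.** *For the rotated Lagrangians there is a canonical isomorphism $\lambda(L_0,\dots,L_n)^{-1}\cong|T^+|$. It respects direct sums and carries (3.3) to (4.1).*

*Proof.* A decaying holomorphic map $v:\Delta_n\to V$ with boundary on linear Lagrangians has $\int v^*\omega=0$, by Stokes' theorem. So the operator is injective.

Integration by parts identifies the orthogonal complement of its image with a space $\mathcal H$. It consists of the closed, exponentially decaying, $V$-valued $(0,1)$-forms $\xi$ whose restriction to $e_k$ takes values in $L_k$.

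The periods $\operatorname{per}\xi=(\int_{e_k}\xi)_k$ lie in $T$. Write $\xi=dw$ with $w$ antiholomorphic. Then $q(\operatorname{per}\xi)=-2\int w^*\omega$, which is positive for $\xi\ne0$. Thus $\operatorname{per}$ embeds $\mathcal H$ as a positive definite subspace. The conjugate complex structure likewise gives a negative definite subspace.

The index is $g-\frac1\pi\sum\vartheta$, summed over the Kähler angles $\vartheta\in(0,\pi)$ at all corners. Conjugation replaces each $\vartheta$ by $\pi-\vartheta$. So the two subspaces have total dimension $(n-1)g$, and $\operatorname{per}\mathcal H$ is maximal positive.

As a quadrilateral degenerates, the gluing isomorphism identifies $\mathcal H$ with $\mathcal H_1\oplus\mathcal H_2$ by splicing, with an exponentially small error. The periods of a glued form therefore converge to the sum of the periods of its two pieces. This is (4.1). ∎

**Lemma 4.2.** *The linear models of $(L,L,M)$ and $(M,L,L)$ are invertible. For the quadruples $(A,A,B,C)$, $(A,B,B,C)$ and $(A,B,C,C)$, the isomorphism (3.3) is the identity of $\lambda(A,B,C)$.*

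*Proof.* Make the angle between the two equal Lagrangians much smaller than the others. For the first claim, move the rotated $M$, through Lagrangians transverse to $L$, to a small rotation of $L$. The index stays constant, so it is zero.

For the second claim, set the small angle to zero. Adding the two repeated entries then maps the space $T$ of the quadruple to $T(A,B,C)$. This map preserves $q$ and is the identity on both copies of $T(A,B,C)$. So corresponding bases of the two copies of $T^+$ pair positively. This persists for small angles. ∎

Now let $(\alpha,\beta,\gamma)$ be subordinate to a framed link $\mathbb L\subset Y$, in the sense of [OS06, §4.1]. Thus $(\beta,\gamma)$ is standard, and its dual pairs are the meridians and longitudes of $\mathbb L$. Let $W=W(\mathbb L)$ be the trace of the surgery.

Sending the core of each handle to its longitude identifies $H_2(W,Y)$ with $Z=(B+C)/B$. Since $H_1(Y)=V/(A+B)$, the subspace $N$ consists of the classes of those $c\in C$ that occur in some $(a,b,c)\in T(A,B,C)$.

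By Wall's description of the intersection form [W], the self-intersection of such a class is $q(a,b,c)$, up to a universal sign. The sign is $+$. Indeed, the genus one triple for a $-1$-framed unknot has small holomorphic triangles, and these have positive area, so $q<0$.

**Proposition 4.3.** *There is a canonical isomorphism $\Lambda(W)=|P|\cong\lambda(A,B,C)^{-1}$. It depends only on $(V,A,B,C)$ and the identification $Z=H_2(W,Y)$, and it respects direct sums.*

*Suppose $(\alpha,\beta,\gamma)$, $(\alpha,\gamma,\delta)$ and $(\alpha,\beta,\delta)$ are subordinate to $\mathbb L_1$, $\mathbb L_2$ and $\mathbb L_1\sqcup\mathbb L_2$. Then $\lambda(B,C,D)=\mathbb Z$, and (3.3) is the composition of homology orientations.*

*Proof.* Choose unitary coordinates in which $B=\mathbb R^g$ and $A=\bigoplus_je^{i\vartheta_j}\mathbb R$, with $0\le\vartheta_j<\pi$. When $A$ is transverse to $B$, a triple $(a,b,c)$ is determined by $c=x+iy$. Solving for $a$ and $b$, and conjugating the coordinates if necessary, gives
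$$q(c)=x\cdot y-\sum_jy_j^2\cot\vartheta_j .$$

The case $A=B=C$ must have $T^+=0$. This shows that, relative to $B$, our rotations replace $A$ by $e^{i\varepsilon}A$ and $C$ by $e^{-i\eta}C$, with $\varepsilon,\eta>0$. We may take $\eta\ll\varepsilon$.

First set $\eta=0$. The form
$$q_\varepsilon(c)=x\cdot y-\sum_jy_j^2\cot(\vartheta_j+\varepsilon)$$
on $C$ descends to $Z=C/(B\cap C)$. The subspace $N$ is defined by $y_j=0$ whenever $\vartheta_j=0$.

On $N\setminus0$, the form $q_\varepsilon$ is strictly larger than the intersection form and converges to it as $\varepsilon\to0$. So $q_\varepsilon$ is positive definite on $P$. The terms with $\vartheta_j=0$ tend to $-\infty$ on $Z\setminus N$. Hence, for small $\varepsilon$, it is negative definite on the sum of a maximal negative subspace of $N$ and a complement of $N$. Therefore $P$ is maximal positive in $(Z,q_\varepsilon)$.

For small $\eta>0$, the form on $B\cap C$ is $-\eta|x|^2+O(\eta^2)$, and the cross terms are $O(\eta)$. So no new positive directions appear, and any lift of $P$ to $C$ is a choice of $T^+$. With Lemma 4.1 this defines the isomorphism. All choices lie in connected sets, so it is canonical.

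For the second statement, $(\beta,\gamma,\delta)$ is a sum of genus one triples covered by Lemma 3.2(2). So its linear model is invertible.

Rotate $A$ by $\varepsilon$ and the other spaces by much smaller angles. By continuity we may compare orientations with those smaller angles set to zero. The map
$$\rho:T(e^{i\varepsilon}A,B,C,D)\to Z=(B+D)/B,\qquad l\mapsto l_C+l_D,$$
pulls $q_\varepsilon$ back to $q$. This is because its domain is spanned by the orthogonal subspaces $T(e^{i\varepsilon}A,B,D)$ and $T(B,C,D)$, and both $q$ and $\rho$ vanish on the latter.

Let $Z_1=(B+C)/B$ and $Z_2=Z/Z_1$. Under $\rho$, the left side of (4.1) gives the positive subspace $P_1\oplus s_\varepsilon(P_2)$. Here $s_\varepsilon:Z_2\to Z$ is the section that is $q_\varepsilon$-orthogonal to $Z_1$. Rule (2a) gives $P=P_1\oplus s(P_2)$ for some other section $s$.

Since $s-s_\varepsilon$ takes values in $Z_1$, the pairing between these two subspaces is block triangular. Its diagonal blocks are $q_\varepsilon|_{P_1}$ and $q_\varepsilon|_{s_\varepsilon P_2}$, which are positive definite. So the orientations agree. ∎

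## 5. Connected sums

The moduli space identifications in this section are due to Ozsváth and Szabó for genus one summands [OS04, §10; OS04b]. We give a different proof, in the spirit of limit linear series. It determines the signs and also covers a genus two summand needed in §8.

Let $\Sigma_0$ be a closed Riemann surface of genus $h$ with a point $p_0$, and let
$$\Xi=\{L\in\operatorname{Pic}^h\Sigma_0:\ H^0(L(-p_0))\ne0\}.$$
This is a theta divisor. The Abel map identifies its complement with an open subset of $\operatorname{Sym}^h(\Sigma_0\setminus p_0)$.

A *tail* is a double or triple diagram on $(\Sigma_0,p_0)$ whose curves lie in a compact subsurface $\Pi\not\ni p_0$ with connected complement. Writing $Q$ for the component of $\operatorname{Sym}^h\Pi$ containing the tori, we require:

- **(T1)** The Abel image of $Q$ misses $\Xi$.
- **(T2)** Every polygonal loop on the tori that is null-homologous in $\Sigma_0$ is contractible in $Q$.

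A genus one diagram made of two or three translates of $c$ and $d$ is a tail, with $\Pi$ a thin neighbourhood of the curves. Its holomorphic polygons are automatically regular.

Fix a double or triple diagram $\mathcal D$ on $(\Sigma,z)$. Attach tails by plumbing, with parameters $t=(t_1,\dots,t_r)$. Each is attached at its point $p_0$, either to a point of $\Sigma$ off the curves and $z$, or to an earlier tail outside its $\Pi$. Call the resulting curves $C_t$, and let $\mathcal D_0$ be the union of the tails. Each domain on $C_t$ is uniquely a connected sum $\psi\#\psi_0$, with $\psi$ on $\Sigma$ and $\psi_0$ supported in the subsurfaces $\Pi$.

Choose a regular nearly symmetric structure $J$ on $\operatorname{Sym}^g\Sigma$, close to the integrable structure $I$. We require $J=I$ near the diagonal and near the divisors of the attaching points. Write $J=I\exp(\mathsf Y)$, and put
$$J_t=I\exp(\chi\mathsf Y)\times I$$
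on the product of the symmetric products away from the necks, and $J_t=I$ elsewhere. Here $\chi$ is a cutoff function on the tail factor. It equals $1$ near $Q$ and has compact support away from $\Xi$ and the necks.

The energy bound of [OS04, §3] holds for $J_t$, and for interpolations to nearly symmetric structures, because colliding points still move holomorphically. So $J_t$ may be used to compute the Floer operations.

**Proposition 5.1.** *Fix a class $\psi\#\psi_0$ of strips of index at most one, or of triangles or continuation strips of index at most zero. The following hold for all sufficiently small $t$ with nonzero coordinates.*

*(a) If the class has a possibly broken $J_t$-holomorphic representative, then $\psi$ and $\psi_0$ have possibly broken holomorphic representatives, and the indices add.*

*(b) If the holomorphic polygons of the tails are regular, then $\mathcal M(\psi\#\psi_0)$ is regular and in bijection with $\mathcal M(\psi_0)\times\mathcal M(\psi)$. The framed problem of each solution is homotopic to the corresponding direct sum through surjective operators.*

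*Proof.* We use notation for one tail. For several, apply Step 1 inductively from the outermost tails, and Step 3 to each tail.

*Step 1: a smooth family.* The nodal curve $C_0$ is of compact type. So the line bundles on $C_t$ whose degree on each component equals its genus form a smooth proper family $\operatorname{Pic}_t$. We have $\operatorname{Pic}_0=\operatorname{Pic}^g\Sigma\times\operatorname{Pic}^h\Sigma_0$. Put
$$X_t=\{(L,[s]):L\in\operatorname{Pic}_t,\ 0\ne s\in H^0(L)\}.$$
For smooth $C_t$ this is $\operatorname{Sym}^{g+h}C_t$.

Take a Poincaré bundle trivial along $z$. Take also a constant divisor $\Gamma$, missing $z$, of large degree on each component. Then $H^0(L)$ is the kernel of a map of vector bundles
$$\mathcal E=H^0(L(\Gamma))\to\mathcal F=L(\Gamma)|_\Gamma,\qquad \operatorname{rk}\mathcal E=\operatorname{rk}\mathcal F+1.$$
So $X=\bigcup X_t$ is the zero set of a section of $\mathcal F(1)$ on $\mathbb P(\mathcal E)$, of expected fibre dimension $g+h$.

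If $L|_{\Sigma_0}\notin\Xi$, then evaluation $H^0(L|_{\Sigma_0})\to L_{p_0}$ is an isomorphism. A section of $L$ is then the same as a section of $L|_\Sigma$. So this part of $X_0$ is, as a scheme,
$$X_0^\circ=\operatorname{Sym}^g\Sigma\times(\operatorname{Pic}^h\Sigma_0\setminus\Xi).$$
It is smooth of the expected dimension. Hence $X$ is smooth along $X_0^\circ$, and $t$ is a submersion there.

Divisors away from the necks, with tail part outside $\Xi$, give a holomorphic product chart for this family. In that chart the tori and $J_t$ are independent of $t$. The projection $X_0\to\operatorname{Pic}^h\Sigma_0$ is $J_0$-holomorphic.

*Step 2: an area bound.* Give the fibres of $\mathbb P(\mathcal E)$ over the $t$-space the Kähler form $\Omega$, the curvature of $\mathcal O(1)$ plus a large multiple of the flat principal polarisation.

This form is exact on each torus. For the polarisation, this is because the curves in one system are disjoint. For $\mathcal O(1)$, it is because the section $s\mapsto s(z)$ does not vanish there. The tori meet in finite sets, so $\Omega$ is exact near their union. Subtract an exact form supported there to get a closed form $\Omega'$ vanishing near the tori.

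Let $\mathcal K$ be a fixed compact set in the product chart containing the supports of $\Omega-\Omega'$ and $J_t-I$. Let $u$ be a $J_t$-curve in our class. By the estimate of [OS04, §3], the area of the part of $u$ in $\mathcal K$ is bounded by a constant times the area of its domain. This is uniform in $t$, since we may use area forms on $C_t$ that are fixed off the necks and have bounded total area.

Outside $\mathcal K$, the area density of $u$ is $u^*\Omega'$. The integral $\int u^*\Omega'$ is topological. It is bounded as $t\to0$, because by (T2) the class is represented by deforming a fixed relative cycle in $X_0^\circ$. The contribution of $\mathcal K$ to this integral is bounded by the previous paragraph. So the total area of $u$ is uniformly bounded.

*Step 3: limits stay in the smooth part.* Gromov compactness applies: $X$ is a closed subvariety of a manifold, and it is smooth wherever there is a boundary condition or a perturbation. So curves with $t\to0$ have a subsequence converging to a broken curve in $X_0$.

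Project the limit to $\operatorname{Pic}^h\Sigma_0$. Spheres become constant. The other components are holomorphic, with boundary outside $\Xi$. Their total intersection number with $\Xi$ is zero, by (T1), (T2) and $\pi_2(\operatorname{Pic}^h\Sigma_0)=0$. By positivity of intersections, the limit lies in $X_0^\circ$.

Its tail component is thus a holomorphic polygon in $\operatorname{Sym}^h(\Sigma_0\setminus p_0)$. Its domain vanishes outside $\Pi$, so it lies in $Q$, where $\chi=1$. The other component is therefore $J$-holomorphic. Intersection numbers with the divisors $\{s(w)=0\}$ identify the two classes as $\psi_0$ and $\psi$. This proves (a).

*Step 4: deformation.* Under the hypothesis of (b), the index excludes breaking and bubbling, and every limit is a regular product solution. Apply the implicit function theorem in the smooth family. It gives exactly one nearby solution for each small $t$, up to translation in the case of strips. By Step 3 there are no others. The linearised operators vary continuously, with constant framed corners, and split at $t=0$. ∎

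By admissibility only finitely many classes matter. Linear models also split under connected sum, so $o_{x_0\times x}=o_{x_0}\otimes o_x$.

**Corollary 5.2.** *For tails with regular polygons, these identifications give a chain isomorphism*
$$\kappa:\widehat{CF}(\mathcal D_0)\otimes CF^\circ(\mathcal D)\to CF^\circ(\mathcal D\#\mathcal D_0).$$
*It commutes with triangle maps and with changes of analytic data. Attaching tails simultaneously, or successively in any order, gives the same map.*

*Proof.* Part (b) handles differentials, triangles and changes of $J$.

The proof above is uniform under small changes of $\chi$ and of the complex structures, and it imposes no condition on the ratios of the $t_i$. By (a), no nonconstant strip of index at most zero occurs during such changes. Their continuation maps, computed in small steps, therefore count only constant strips and are the identity. ∎

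## 6. Naturality

Call two curve systems on $(\Sigma,z)$ *equivalent* if they differ by isotopies and handleslides. By [JTZ, Theorem 2.38], maps for equivalences, stabilisations and diffeomorphisms define a functor of based 3-manifolds if they satisfy four axioms. These are functoriality, commutativity of distinguished rectangles, continuity and handleswap invariance.

We use the following part of the proof of [AM, Theorem 1.1].

**Theorem 6.1** (Abouzaid–Manolescu [AM, §§4–5]). *Give the tori of equivalent systems the Lie group Pin structures coming from one Pin structure on their common span.*

*(i) Isotopies and handleslides determine generators $\Theta(\alpha,\alpha')$ of the top groups of $HF^-(\alpha,\alpha')$. They are invariant under diffeomorphisms, and the product of $\Theta(\alpha,\alpha')$ and $\Theta(\alpha',\alpha'')$ is $\Theta(\alpha,\alpha'')$.*

*(ii) The resulting maps on $HF^\circ_{AM}$ satisfy the continuity and handleswap axioms.*

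Part (i) expresses the absence of monodromy around loops of isotopies and handleslides.

A system as in (i) is unique. The ratio of two such systems is a sign that is multiplicative, invariant under diffeomorphisms, and trivial on small isotopies. All handleslides on $\Sigma$ are diffeomorphic, so they have a common sign $e$. The three cuffs of a pair of pants give a cycle of three handleslides. Hence $e^3=1$, and $e=1$. In particular the same classes serve for changes of $\alpha$ and of $\beta$.

For a small translate, $\Theta$ is the positive generator, since both are idempotent.

**Lemma 6.2.** *Attach a tail $(c,c')$ at $p\in\Sigma$. For any equivalent systems missing $p$,*
$$\Theta(\alpha\cup c,\alpha'\cup c')=\kappa\big(\theta^+\otimes\Theta(\alpha,\alpha')\big).$$

*Proof.* Both sides generate the top group, so they differ by a sign $e(\alpha,\alpha')$. By Corollary 5.2 this sign is multiplicative. It is invariant under diffeomorphisms fixing a disc about $p$. The argument just given shows that it is $1$ on isotopies and handleslides avoiding $p$.

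The remaining move, an isotopy across $p$, is realised by pushing $p$ around a loop $l$. The map $l\mapsto e(\alpha,\operatorname{push}_l\alpha)$ is a homomorphism. By multiplicativity it is independent of $\alpha$ within its equivalence class.

This homomorphism kills loops disjoint from $\alpha$, so it factors through the mod 2 first homology of the handlebody. It is invariant under diffeomorphisms of the handlebody, hence under $GL_g(\mathbb F_2)$. So it is trivial when $g\ge2$. For $g=1$, first attach another tail away from the isotopy and use Corollary 5.2. ∎

Define the equivalence maps by multiplication by $\Theta$, using Lemma 4.2 to trivialise $\lambda$. Define stabilisation by $\kappa$ and the positive generator of the tail $(c,d)$.

Functoriality and the commutation of $\alpha$- with $\beta$-equivalences follow from associativity. Stabilisations commute with equivalences and with each other, by Lemmas 3.2 and 6.2 and Corollary 5.2. All these maps commute with diffeomorphisms by construction.

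Continuity and handleswap invariance transfer from Theorem 6.1 through (3.2), provided the relevant diffeomorphisms act trivially on $\ell(V,A,B)$. A diffeomorphism isotopic to the identity acts trivially on $V$. A handleswap diffeomorphism acts only on a genus two summand $A_0\oplus B_0$, by a transvection of $A_0$ and its inverse transpose on $B_0$. It is joined to the identity through automorphisms of $(V,A,B)$, so it too acts trivially on $\ell$.

We obtain functors $HF^\circ(Y,\mathfrak s)$, on which isotopic diffeomorphisms induce equal maps.

## 7. Two-handles

Let $M_k=\#^k(S^1\times S^2)$.

**Lemma 7.1.** *The positive generators of all standard diagrams of $M_k$ define one class $\Theta\in HF^-(M_k)$. It is fixed by all diffeomorphisms.*

*Proof.* Stabilisations and diffeomorphisms of diagrams preserve positive generators, and any two standard diagrams become diffeomorphic after stabilisation. So it suffices to show that the based mapping class group acts trivially on the top group $\mathbb Z$.

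By Laudenbach [La], this mapping class group surjects onto $\operatorname{Aut}(F_k)$, with kernel generated by twists about the $k$ standard spheres. These twists preserve a standard diagram, and so do representatives of the signed permutations of the free generators. They therefore act trivially.

For $k\ge2$, the group $\operatorname{Aut}(F_k)$ is generated by the signed permutations and the automorphism $x_1\mapsto x_2$, $x_2\mapsto(x_1x_2)^{-1}$. The latter has order three, so it also acts trivially on $\mathbb Z$. ∎

For a framed link $\mathbb L$ and $\mathfrak s\in\mathrm{Spin}^c(W(\mathbb L))$, choose a subordinate triple. Using Proposition 4.3, define
$$F_{\mathbb L,\mathfrak s}(o\otimes x)=\mu_{\mathfrak s}(o\otimes\Theta\otimes x).$$

**Proposition 7.2.** *This map is independent of the triple, natural under diffeomorphisms, and invariant under handleslides of $\mathbb L$. It satisfies the composition law for $\mathbb L=\mathbb L_1\sqcup\mathbb L_2$.*

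*Proof.* Any two subordinate triples are related by ambient isotopies, equivalences of the three curve systems, and stabilisations by the tail $(d,c,c')$. The same moves realise handleslides of $\mathbb L$, together with the accompanying identification of the traces. See [OS06, §4] and [J16, §§6, 8].

Under an equivalence, $\mu$ commutes with the transition maps, by associativity and Lemma 4.2. The class $\Theta$ is preserved, by Lemma 7.1. The data $(V,A,B,C)$ and $Z=H_2(W,Y)$ do not change, so neither does the isomorphism of Proposition 4.3.

Under a stabilisation, the linear model gains an invertible summand. The added triangle counts $+1$, by Corollary 5.2 and Lemma 3.2. Naturality under diffeomorphisms holds by construction.

For the composition law, take the quadruple of Proposition 4.3. By Corollary 5.2 and Lemma 3.2, the product of the positive generators of $(\beta,\gamma)$ and $(\gamma,\delta)$ is the positive generator of $(\beta,\delta)$. Associativity then gives the sum over $\mathrm{Spin}^c$ structures, as in [OS06, §4], with the lines identified by (3.3). By Proposition 4.3, this identification is the composition of homology orientations. ∎

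## 8. One- and three-handles

Let $Y'$ be obtained from $Y$ by replacing a ball $\mathbf B$, missing the basepoint, with a punctured $S^1\times S^2$. On such summands we always use the torsion $\mathrm{Spin}^c$ structure, and we omit $\mathrm{Spin}^c$ structures from the notation.

Choose a Heegaard surface meeting $\mathbf B$ in a disc, and a tail $(c,c')$ for the summand. The Mayer–Vietoris sequence identifies $H_1(c)$ with $H_2(S^1\times S^2)$. Corollary 5.2 gives an isomorphism
$$\kappa_{\mathbf B}:\big(\mathbb Z\theta^+\oplus|H_2(S^1\times S^2)|\big)\otimes HF^\circ(Y)\to HF^\circ(Y').$$

**Lemma 8.1.** *The map $\kappa_{\mathbf B}$ is independent of the diagrams and natural under diffeomorphisms. It commutes with $\kappa_{\mathbf B'}$ and with $F_{\mathbb L}$ whenever $\mathbf B'$ and $\mathbb L$ are disjoint from $\mathbf B$.*

*Proof.* We use the relative Reidemeister–Singer theorem [JTZ, §2] and the uniqueness of the genus one splitting of $S^1\times S^2$. Together they show that two choices differ by isotopies preserving $\partial\mathbf B$, stabilisations outside $\mathbf B$, and equivalences of curves on $\Sigma$. The equivalences may cross the disc.

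The map $\kappa$ commutes with these moves, by Corollary 5.2 and Lemmas 3.2 and 6.2. The commutation statements follow from Corollary 5.2. For $F_{\mathbb L}$, use the tail of three parallel curves and Lemma 3.2(3). ∎

Let $K=S^1\times\mathrm{pt}$ in the summand, with any framing. Identify $Y'(K)$ with $Y$ by a diffeomorphism equal to the identity outside $\mathbf B$. By Cerf's theorem on diffeomorphisms of the 3-ball, it is unique up to isotopy. Let $O\subset\mathbf B$ be the dual $0$-framed unknot, so that $Y(O)=Y'$ and $\Lambda(W(O))=|H_2(S^1\times S^2)|$.

**Lemma 8.2.** *We have $F_K\kappa_{\mathbf B}(\theta^+\otimes x)=x$. We also have $F_O(\nu\otimes x)=e_0\,\kappa_{\mathbf B}(\nu\otimes x)$ for a universal sign $e_0$.*

*Proof.* Attach the tail $(c,c',d)$, respectively $(c,d,c')$, to a triple $(\alpha,\beta,\beta')$ with $\beta'$ a small translate of $\beta$. Apply Corollary 5.2.

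In the first case the tail contributes one triangle, with three positive corners. So the composite is the stabilisation map.

In the second case it contributes one triangle, with output $\theta^-$. Its sign depends only on the tail, and all such tails are diffeomorphic. ∎

A 1-handle attached along a framed $0$-sphere $S\subset Y$ gives a cobordism $Y\to Y(S)$ with $\Lambda=\mathbb Z$. Every 3-handle cobordism between connected manifolds is the reverse of one of these.

Choose a ball $\mathbf B\supset S$, which we call a *marking*. Define the 1-handle map by
$$G(x)=\kappa_{\mathbf B}(\theta^+\otimes x).$$
Define the 3-handle map $E$ to vanish on the image of $G$ and to satisfy $E\circ F_O=\mathrm{id}$. In this equation the two homology orientation lines are composed to give $\Lambda(Y\times I)=\mathbb Z$. By Lemma 8.2, $E$ is a universal sign times $\kappa_{\mathbf B}^{-1}$ followed by contraction with $|H_2(S^1\times S^2)|^{-1}$.

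**Proposition 8.3.** *The maps $G$ and $E$ do not depend on the marking.*

*Proof.* Up to isotopy, a marking is a neighbourhood of $S\cup a$, where $a$ is an arc joining the two feet of $S$. By the light bulb trick, only the homotopy class of $a$ matters. Write $X_a$ for either $G$ or $E$ defined with this marking.

*Step 1: a model.* Let $\Sigma_1=\mathbb R^2/\mathbb Z^2$, punctured at $p_0=(-\frac14,\frac12)$, be the Heegaard torus of an auxiliary punctured $S^1\times S^2$. The vertical circles bound discs on both sides. Put the feet of $S$ at $q_\pm=(\pm\frac14,0)$.

Let $a$ and $\bar a$ be the horizontal segments joining the feet through $(0,0)$ and $(\frac12,0)$ respectively. Put
$$c=\{x=0.4\},\qquad \bar c=\{x=0.1\},\qquad K_0=\{y=\tfrac14\}.$$
Then $a$ misses $c$, and $\bar a$ misses $\bar c$.

Surgery on $K_0$ turns the model into a ball containing $S\cup a$. Identify this ball with the given marking in $Y$. Let $Y_1\cong Y\#(S^1\times S^2)$ be the manifold containing the model, so that $Y_1(K_0)=Y$.

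A neighbourhood of $K_0$ and the sphere through $c$ is a summand disjoint from $S\cup a$. Write $\kappa_1$, $G_1$ and $F_O$ for its maps, with or without surgery on $S$.

*Step 2: $X_{\bar a}$ carries $\operatorname{im}G_1$ into $\operatorname{im}G_1$.* Let $\Sigma_0$ be $\Sigma_1$ with a tube joining $q_\pm$, and let $b$ be a small circle about $q_+$. Let $\Pi$ be the pair of pants obtained from $\{0.05\le x\le0.45\}$ by deleting a smaller disc about $q_+$.

The map $-1$ extends to a hyperelliptic involution $\iota$ of $\Sigma_0$, with $\iota\Pi\cap\Pi=\emptyset$. For any $\iota$-invariant complex structure, the only degree two divisors that move in a pencil are the $w+\iota w$. So (T1) holds. Condition (T2) holds because $\pi_1\operatorname{Sym}^2\Pi=H_1(\Pi;\mathbb Z)$ injects into $H_1(\Sigma_0;\mathbb Z)$.

Consider the tails
$$\mathcal T=(\{c,b\},\{c',b'\}),\qquad \bar{\mathcal T}=(\{\bar c,b\},\{\bar c',b'\}).$$
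Each gives a diagram of $Y_1(S)$. Their strips are products of bigons and constants, so they are regular. Write their generators as $\theta^{\pm\pm}$, with the first sign referring to $c$ or $\bar c$.

The $\iota$-invariant complex structures form a connected set. It contains structures with a long neck around $a$ and the tube, and structures with a long neck around $\bar a$ and the tube. By Corollary 5.2, the map $\kappa$ for $\mathcal T$ is thus $\kappa_a(1\otimes\kappa_1)$, and the map for $\bar{\mathcal T}$ is $\kappa_{\bar a}(1\otimes\kappa_1)$. In particular, in the diagram with tail $\mathcal T$, the image of $G_1$ is the sum of the $\theta^{++}$ and $\theta^{+-}$ summands.

The curve $\bar c$ is a handleslide of $c$ over $b$ inside $\Pi$. Make $c$ and $\bar c$ meet in two points by a finger move at $y=\frac12$. The transition map between the two diagrams, in either direction, is a composite of two triangle maps with tails in $\Pi$. Each uses a top generator as one input.

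A tail triangle $\psi_0$ from $y$ to $w$ has index equal to the number of minus signs in $w$ less the number in $y$; see [OS04, §9]. If $\psi\#\psi_0$ contributes, Proposition 5.1(a) gives $\operatorname{ind}\psi\ge0$, and so $\operatorname{ind}\psi_0\le0$. By compactness this remains true after a small generic perturbation of $J_t$. So *the transition maps do not increase the number of minus signs.*

Now $G_{\bar a}G_1x$ lies in the $\theta^{++}$ summand for $\bar{\mathcal T}$. It therefore lies in that summand for $\mathcal T$, and hence in $\operatorname{im}G_1$.

An element of $\operatorname{im}G_1$ has no $\theta^{--}$ component for $\mathcal T$, so it has none for $\bar{\mathcal T}$. Hence $E_{\bar a}$ sends it into $\operatorname{im}G_1$.

*Step 3: $X_{\bar a}=X_a$ for $S\subset Y_1$.* By Lemma 8.2, the source of these maps is $\operatorname{im}G_1\oplus\operatorname{im}F_O$. Both arcs miss $K_0$, so both maps commute with $F_O$ and $F_{K_0}$, by Lemma 8.1. In $Y$ the two arcs lie in a ball, so they are homotopic and define the same map there. This proves equality on $\operatorname{im}F_O$.

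By Step 2, $X_{\bar a}G_1=G_1f$ for some map $f$. Apply $F_{K_0}$ and use $F_{K_0}G_1=\mathrm{id}$. This shows that $f$ is the map $X_a$ for $S\subset Y$. So $X_{\bar a}G_1=G_1X_a=X_aG_1$.

*Step 4: arbitrary arcs.* Let $a'$ be any other arc joining the feet in $Y$. We have $\pi_1Y_1=\pi_1Y*\langle\tau\rangle$, where $\tau=\bar aa^{-1}$. Choose a framed knot $K\subset Y_1$ representing $\tau(a'a^{-1})^{-1}$, disjoint from $S\cup a\cup\bar a$, and meeting the sphere through $c$ once.

Cancellation identifies $Y_1(K)$ with $Y$. It fixes $S\cup a$ and takes $\bar a$ to an arc homotopic to $a'$. By Lemma 8.1 and Step 3,
$$X_{a'}F_K=F_KX_{\bar a}=F_KX_a=X_aF_K .$$
Finally, $F_K$ is surjective, by Lemma 8.2 applied to a neighbourhood of $K$ and the sphere. Hence $X_{a'}=X_a$. ∎

**Corollary 8.4.** *The maps $G$ and $E$ are natural under diffeomorphisms. They commute with the maps of disjoint 1-handles, links and 3-handles, when all levels are connected. A cancelling pair of handles induces the map of the cancellation diffeomorphism. All these identities respect the composition of homology orientations.*

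*Proof.* For commutation, choose the markings disjoint from each other and from the link. Then use Lemma 8.1 and (2b).

A cancelling pair is supported in a ball. Use that ball as the marking, and apply Lemma 8.2 or the definition of $E$. ∎

## 9. Proofs of the main results

*Proof of Theorem A.* Trivialise a neighbourhood of the arc in $W$. Decompose its complement into 1-handles, then 2-handles along a link $\mathbb L$, then 3-handles, followed by a diffeomorphism $\phi$ onto $Y_1$. Use §2 to identify $\Lambda(W)$ with the tensor product of the lines of the pieces, and put
$$F_{W,\mathfrak s}=\phi_*\circ E\cdots E\circ F_{\mathbb L,\mathfrak s}\circ G\cdots G .$$

By Cerf theory, in the form used in [J16, §8], any two such decompositions are related by the following moves, each with its induced change of the later attaching maps and of $\phi$:

- isotopies in a level;
- reordering and sliding handles of the same index;
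- creating or cancelling a pair of indices $(1,2)$ or $(2,3)$.

Invariance under isotopies follows from naturality. Reordering and sliding 2-handles is covered by Proposition 7.2. Reordering 1- or 3-handles is covered by Corollary 8.4. A slide of such a handle is an isotopy performed after the other handle has been attached [J18], so it is covered too.

For a cancelling pair, split its 2-handle off from $\mathbb L$ by Proposition 7.2. The $\mathrm{Spin}^c$ sum has a single term, because $H^1(\,\cdot\,;\mathbb Z)$ of that handle's trace surjects onto $H^1(\,\cdot\,;\mathbb Z)$ of the splitting level. Then apply Corollary 8.4. In every case, associativity in §2 shows that the identifications with $\Lambda(W)$ agree.

Changing the trivialisation along the arc changes the boundary identifications only by diffeomorphisms supported near the basepoints. These are isotopic to the identity through based diffeomorphisms. So $F_{W,\mathfrak s}$ is well defined.

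Property 1 follows by transporting a decomposition. Property 2 follows from the decomposition with no handles.

For property 3, concatenate decompositions of $W_1$ and $W_2$. By general position and Corollary 8.4, move the 3-handles of $W_1$ past the 1- and 2-handles of $W_2$. Then move the 1-handles of $W_2$ below the link of $W_1$. No $\mathrm{Spin}^c$ sums arise here, because the first cohomology of a 1- or 3-handle cobordism surjects onto that of each end. Finally, merge the two links by Proposition 7.2. This gives the stated sum, with homology orientation $o_2\circ o_1$. ∎

*Proof of Proposition B.* Let $f$ be the diffeomorphism of $S^1\times S^2$ that rotates the standard genus one diagram by $\pi$. It reverses $c$. By Lemma 3.2, it acts on $\widehat{HF}=\mathbb Z\theta^+\oplus\mathbb Z\theta^-$ as $\operatorname{diag}(1,-1)$.

The 1-handle cobordism from $S^3$ and the trace of the $0$-framed unknot have images generated by $\theta^+$ and $\theta^-$ respectively. The map $f$ extends over both, as the identity on $S^3$: rotate the attaching region by $\pi$ in a collar.

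Invariance without homology orientations would force one of $\pm f_*$ to fix both generators. Neither does. ∎
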